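# The partition relation $\omega_1\to(\alpha,n)^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZFC that $\omega_1\to(\alpha,n)^3$ for every countable ordinal $\alpha$ and every finite $n$. The same relation holds for every uncountable set of reals. This answers a question going back to Erdős and Rado.

## 1. Introduction

For a linear order $X$, the relation $X\to(\alpha,n)^3$ says that every 3-uniform hypergraph on $X$ has an independent set of order type $\alpha$ or a clique of size $n$.

Baumgartner and Hajnal [1] proved $\omega_1\to(\alpha)^2_k$ for all countable $\alpha$ and finite $k$. The corresponding problem for triples asks whether $\omega_1$ and $\mathbb R$ satisfy $X\to(\alpha,n)^3$ for all countable $\alpha$ and finite $n$; see [3, 6]. The previous results are:

- $\mathbb R\to(\omega+m,4)^3$ for finite $m$ (Erdős and Rado [3]);
- $\omega_1\to(\omega+m,4)^3$, and later $\omega_1\to(\omega+\omega+1,4)^3$ (Milner and Prikry [11, 12]);
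- $P\to(\omega+m,n)^3$ and $P\to(\omega+\omega+1,4)^3$ for every non-special partial order $P$ (Jones [6]);
- $\omega_1\to(\omega+\omega+1,n)^3$ (Jones [8]).

The classical tools in this area are polarised relations between a countable and an uncountable set, as studied by Jones [7] and by Klausner and Weinert [9]. We settle the problem by a different method.

**Theorem.** *Let $\alpha<\omega_1$ and $n<\omega$. Then $\omega_1\to(\alpha,n)^3$. Also $X\to(\alpha,n)^3$ for every uncountable $X\subseteq\mathbb R$.*

We do not treat general non-special partial orders. It is well known that $n$ cannot be replaced by $\omega$, even for $\alpha=\omega+2$: embed $\omega_1$ in $2^\omega$, let $\Delta$ denote the first difference, and take the triples $x<y<w$ with $\Delta(x,y)>\Delta(y,w)$.

**Outline.** Points are chosen through approximations called *states*. A state is refined by a *move*, which is an ultrafilter-generic descent into a countable elementary submodel. In §§2–5 we construct moves with two properties: consecutive moves of one state count as a single move, and the moves of a state cannot be detected from its left.

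An independent set is then grown by letting states *branch*. In §§6–7 we show that a rule for branching can fail in only one way. In §§8–9 we use clique-like configurations with $\ell$ layers to manufacture finitely many rules. If all of them fail, we obtain configurations with $\ell+1$ layers, and eventually a clique.

The use of idempotent ultrafilters goes back to Galvin and Glazer (see [5]). For coheirs in Ramsey theory see [2]. Interleaving patterns and games were used for countable partition ordinals by Larson [10] and Schipperus [13]. Section 8 uses the usual box-norm argument [4].

## 2. Conventions and time

Fix $\alpha\ge1$, $n\ge3$ and $H\subseteq[\omega_1]^3$. Until §10, assume for a contradiction that **$H$ has no $n$-clique and no independent set of type $\omega^\alpha$.**

Choose a finite $n^*$ with $n^*\to(n)^3_2$. Let $\rho^*=\alpha\oplus\alpha$ (natural sum), and let $\gamma$ be the least additively indecomposable ordinal above $\omega+\rho^*$. Put $\gamma'=\gamma+\omega$ and $\theta=\gamma\cdot2$.

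We speak of ultrafilters in probabilistic language. A statement about $y\sim p$ holds *almost surely* (a.s.) if its truth set belongs to $p$. Successive draws are iterated ultrafilter quantifiers, in the order written. Any finitely many almost sure statements hold for some actual outcome.

We use the following standard fact [5, Chapter 2].

**Fact.** *If $\mathcal S$ is a compact Hausdorff semigroup in which every map $x\mapsto xy$ is continuous, then $a\mathcal Sb$ contains an idempotent for all $a,b\in\mathcal S$.*

Let $\Sigma=\omega^{<\omega}$ under concatenation. Let $T$, the monoid of *times*, consist of the finitely supported functions $\omega_1\to\Sigma$. Write $t_K$ for $t\restriction K$. Ultrafilters involving $T$ are defined only on sets that depend on finitely many coordinates of $T$.

Given an ultrafilter $G$ on $\Sigma$, call $f:\Sigma\to2$ *continuous* if for each $s$ we have $f(sg)=f(s)$ for $G$-almost every $g$.

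**Lemma 1.** *There are idempotent ultrafilters $G$ on $\Sigma$ and $S$ on $T$ with these properties.*

(a) *For each $i$, almost every $g\sim G$ begins with $0^i$. Each $A\in G$ is dense above some $g_0$: every extension of $g_0$ has an extension in $A$.*

(b) *Each coordinate of $S$ has marginal $G$. If $G_k$ denotes $G$ placed in coordinate $k$, then $SG_kS$ and $S$ agree on every pair of coordinates.*

(c) *Let $K\subseteq k<\omega_1$ be finite and $\varphi:\Sigma^K\times\Sigma\to2$. Let $\varphi^S(x,s)$ be the almost sure value of $\varphi(xt_K,s)$ for $t\sim S$. If all the functions $\varphi(x,\cdot)$ and $\varphi^S(x,\cdot)$ are continuous, then $\varphi(t_K,t_k)=\varphi(t_K,\emptyset)$ a.s.*

*Proof.* The ultrafilters satisfying (a) form a closed subsemigroup of $\beta\Sigma$. It is nonempty because the nowhere dense sets form an ideal containing no cone. Let $G$ be an idempotent in it.

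Construct $S$ by recursion on coordinates, taking unions at limits. Given $S_{<k}$, consider its extensions to coordinate $k$ that have marginal $G$ there and satisfy (c) at $k$. They form a closed set containing $f=S_{<k}G_k$.

This set is a semigroup. Indeed, for successive draws $t,t'$, the value of $\varphi(t_Kt'_K,t_kt'_k)$ over $t'$ is $\varphi^S(t_K,t_k)$. Since $(\varphi^S)^S=\varphi^S$, its value over $t$ is $\varphi^S(\emptyset,\emptyset)$, as required.

Take an idempotent $u$ of the form $fxf$ in this semigroup. On coordinates $\{j,k\}$ with $j<k$ we have $G_ju=u=uG_k$, which gives (b). ∎

Let $\mathbb V$ be the set of sets of hereditary size at most $2^{\aleph_0}$, with a fixed well-ordering. A *law* is an ultrafilter on $T\times\mathbb V$ concentrating on $T\times Y$ for some countable $Y$. We identify a law with its least code in $\mathbb V$. If the second coordinate of a law $p$ is a.s. itself a law, let $\mu p$ be the composite: draw $(t,p')\sim p$, then $(t',y)\sim p'$, and return $(tt',y)$.

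The *base structure* is $\mathbb V$ with $\in$, the well-ordering, and names for $G,S,H,\alpha$. A *structure* $\mathfrak A$ is an expansion of it by countably many relations.

An *observer* for $\mathfrak A$ is a pair $(C,a)$, where $C\prec\mathfrak A$ is countable, $a:\Sigma\to\mathbb V$, and the truth value of $\varphi(a(s))$ is continuous in $s$ for every formula $\varphi$ over $C$. Put $k=C\cap\omega_1$. A law $p$ is *tame* for this observer if, for every $s$, finite $K\subseteq k$ and formula $\varphi$ over $C$,
$$\varphi(t_K,y,a(st_k))\iff\varphi(t_K,y,a(s))\qquad\text{for almost every }(t,y)\sim p.\tag{1}$$
It is *tame over $B$* if it is tame for every observer, for any structure, with $B\subseteq C$.

Laws with trivial time are tame. By Lemma 1(c), so is the law of $(t,f(t_K))$ for $t\sim S$ and $f$ definable over $C$. Ultrafilter limits of tame laws are tame. Finally, if $p$ and almost every $p'$ drawn from it are tame, then $\mu p$ is tame. To see this, apply (1) first to $p'$, and then to $p$ with the formula "$\varphi(t_Kt'_K,y,\cdot)$ for almost every $(t',y)\sim p'$".

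## 3. Machines

Fix a countable $M\prec H(\chi)$, for a sufficiently large $\chi$, containing the base structure. Put $M_0=M\cap\mathbb V$ and $z=M\cap\omega_1$.

A *machine* is a triple $m=(C,a,o)$, where $C$ is countable, $k=C\cap\omega_1$ is an ordinal, and $a,o:\Sigma\to\mathbb V$. The values of $a$ are its *anchors* and those of $o$ its *outputs*. We use the following notation:

- $C_m=C$ and $a(m)=a(\emptyset)$;
- $m[s]=(C,a(s\,\cdot),o(s\,\cdot))$ is the *shift* by $s$, and $mt=m[t_k]$ for $t\in T$;
- $\operatorname{out}(m)$ is the distribution of $o(g)$ for $g\sim G$.

For $c\in\mathbb V$, let $\mathcal I(c)$ be the set of $\sigma$-ideals $J\in M$ on $\mathbb V$ with $c\notin\bigcup(J\cap M)$. Write $J|Y=\{A:A\cap Y\in J\}$. An *index* is a triple $(\bar c,J,X)$, where $\bar c$ is a finite injective sequence from $\mathbb V$, $J\in\mathcal I(\bar c)$, and $X\in M$ is a set of sequences of the same length containing $\bar c$.

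From $J$ and $X$ we build a machine with $C=M_0$, together with $J$-positive sets $X_s\in M$ decreasing along extensions. Start with $X_\emptyset=X$.

- If $s$ does not end in $0$, choose $a(s)\in X_s\setminus\bigcup(J\cap M)$. Enumerate the sets in $M$ containing $a(s)$, and let $X_{s0^i}$ be the intersection of $X_s$ with the first $i$ of them. Put $a(s0^i)=a(s)$.
- For every $s$, let $X_{s^\frown j}$, $j\ge1$, list all positive subsets of $X_s$ in $M$. Choose $o(s)\in X_s\cap M$.

By Lemma 1(a), for every $s$ and every $Z\in M$ containing $a(s)$,
$$a(sg),\,o(sg)\in Z\qquad\text{for almost every }g\sim G.\tag{2}$$
If $c$ is an entry of $\bar c$, let $m_c$ be the machine obtained by taking the corresponding entry of each anchor and output.

Only countably many machines have been built. Let $B$ be a countable set containing all of them and all elements of $M_0$.

**Lemma 2.** *There is an ultrafilter $\mathcal W$ on indices such that each instance of the following holds almost surely.*

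(W1) *If $(c_1,\dots,c_j)\in Z\in M$, then each $c_i$ occurs in $\bar c$, and the corresponding entries of every member of $X$ form a tuple in $Z$.*

(W2) *If $\mathcal Z\in M$ and $c\in\bigcap(\mathcal Z\cap M)$, then all anchors of $m_c$ lie in $\bigcap(\mathcal Z\cap M)$.*

(W3) *If $\mathcal P\in M$ and $\mathcal I(c)\subseteq\mathcal P$, then for every $Y\notin J$ the projection of $J|Y$ to the $c$-entry belongs to $\mathcal P$.*

*Proof.* It suffices to satisfy finitely many instances. List the relevant objects as $\bar c$, and choose $X$ to satisfy (W1). Let $J_0$ be the $\sigma$-ideal generated by the pullbacks of the complements of members of the families $\mathcal Z$. By elementarity $J_0\in\mathcal I(\bar c)$, and any $J\supseteq J_0$ satisfies (W2).

Let $\mathcal P'\in M$ consist of the ideals whose projections lie in the given classes $\mathcal P$. Then $\mathcal I(\bar c)\subseteq\mathcal P'$. Let $J_{\xi+1}$ be generated by $J_\xi$ and all $Y$ with $J_\xi|Y\notin\mathcal P'$, and take generated $\sigma$-ideals at limits. The sequence stabilises at a stage in $M$.

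We claim that $J_\xi\in\mathcal I(\bar c)$ for all $\xi\in M$. Every member of $J_\xi\cap M$ is covered by countably many generators in $M$. Moreover, if $\bar c\in Y\in M$ and $J_\eta\in\mathcal I(\bar c)$, then $J_\eta|Y\in\mathcal I(\bar c)$, so $Y$ is not added at stage $\eta$. The claim follows by induction. The final ideal satisfies (W3). ∎

Write $\mathcal W_c$ for the distribution of $m_c$.

## 4. An idempotent reflection

A *timed reflection* is a family $P=(P_c)_{c\in\mathbb V}$ of laws on $T\times M_0$, each with time marginal $S$, satisfying:

(R1) $f_*P_c=P_{f(c)}$ for every $f:\mathbb V\to\mathbb V$ in $M$.

(R2) For every relation $\Phi\in M$ and finite $K\subseteq z$, the value of $\Phi(t_K,y)$ for $(t,y)\sim P_c$ equals the value of $\Phi(t_K,c)$ for $t\sim S$.

(R3) Each $P_c$ is tame over $B$.

An *instant reflection* is defined in the same way, with trivial time in place of $S$. Forgetting time takes $P$ to an instant reflection $P^0$. Note that (R2) transfers every property in $M$ from $c$ to almost every $y$.

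For a law $p$, put $P\cdot p=\mu(P_p)$. Define a product by $(PP')_c=P\cdot P'_c$.

**Lemma 3.** *This product is associative and continuous in its left factor. The timed reflections and the instant reflections each form a compact semigroup, mixed products are timed, and $P\mapsto P^0$ is a continuous homomorphism.*

*Proof.* The defining conditions are closed, and $\mu$ is continuous. Condition (R1) for $PP'$ follows from (R1) for $P$ applied to $f_*$. The time marginal of $P'_c$ transfers to almost every reflected law, and $SS=S$.

For (R2), fix $\Phi$ and $K$. The statement that $P'_c$ satisfies (R2) relative to $c$ for all translates $\Phi(x\,\cdot,\cdot)$, $x\in\Sigma^K$, is a single property in $M$ of the pair $(c,P'_c)$. It therefore holds for almost every reflected pair. Apply (R2) for $P$ to the resulting relation.

For (R3), reflect the pair $(P'_c,B)$. Almost every resulting law is tame over a countable $B'\in M$, and $B'\subseteq M_0\subseteq B$. Composites of tame laws are tame.

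Finally, (R1) applied to $\mu$ gives, with $d=P'_p$,
$$P\cdot(P'\cdot p)=\mu(\mu_*P_d)=\mu\mu P_d=(PP')\cdot p.$$
This proves associativity. The assertion about $P^0$ is immediate from (R1). ∎

Let $V_c$ be the law of $(t,mt)$, where $m\sim\mathcal W_c$ and then $t\sim S$. Let $R_c$ be $V_c$ followed by a draw from $\operatorname{out}$. Then $R$ is a timed reflection. Condition (R1) follows from (W1). Condition (R2) follows from (2), the tameness of $S$, and (W1). Condition (R3) holds because $B$ contains the machines.

**Lemma 4.** *There is a timed reflection $Q$ such that, with $e=Q^0R^0$,*
$$QRQ=Q\qquad\text{and}\qquad eQ=Q.$$
*Any prescribed instant reflection $P$ can be made a left factor of $Q$.*

*Proof.* Choose an instant idempotent $e=PxR^0$, and put $Q'=ePx$. Then $Q'R^0=e$ and $eQ'=Q'$.

The timed reflections with instant part $e$ form a compact semigroup $\mathcal T$, which contains $f=Q'R$. Choose an idempotent $u\in f\mathcal Tf$, write $u=vf$ with $v\in\mathcal T$, and put $Q=uvQ'$. Then $Q^0=Q'$, $QR=u$ and $uQ=Q$. Also $eu=u$, because $ef=f$. ∎

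Put $L_c=Q\cdot V_c$.

## 5. States and moves

A *payload* is a finite sequence $b$ from $\mathbb V$ beginning with $M_0,B$. For $\beta\le\theta+1$ define recursively
$$q_\beta(b)=\bigl(b,\langle L_{q_\xi(b)}:\xi<\beta\rangle\bigr).$$

A *token of level $\beta$* is any object $q$ of this shape. It has a finite sequence beginning with countable sets $C_q,B_q$, and laws $L^q_\xi$ for $\xi<\beta$, called its *launches*. A *state of level $\beta$* is a machine whose anchors and outputs are tokens of level $\beta$. Tokens and states can be truncated to lower levels. Put
$$\operatorname{pt}(q)=C_q\cap\omega_1,\qquad \operatorname{pt}(m)=\operatorname{pt}(a(m)).$$

We define *soundness* for a structure $\mathfrak A$ by recursion on levels. A state $(C,a,o)$ is sound if $(C,a)$ is an observer and, for every $s$:

- $a(s)$ is a sound token with $C\subseteq C_{a(s)}$;
- for $g\sim G$, the token $o(sg)$ is a.s. sound, and a.s. agrees with $a(s)$ on any given formula over $C$.

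A token $q$ is sound if $C_q\prec\mathfrak A$ and its launches satisfy the following, for $\eta<\xi$.

(i) $L^q_\xi$ has time marginal $S$, concentrates on sound states of level $\xi$ belonging to $C_q$, and truncates to $L^q_\eta$. It is unchanged if $(t,m)$ is replaced by $(tt',mt')$ with $t'\sim S$. Each element of $C_q$ lies a.s. in $C_m$.

(ii) Draw $(t,m)\sim L^q_\xi$, then $y\sim\operatorname{out}(m)$, then $(t',m')\sim L^y_\eta$. Both $(tt',m')$ and $(t',m')$ have law $L^q_\eta$.

(iii) $L^q_\xi$ is tame over $B_q$.

(iv) For $\varphi$ over $C_q$ and finite $K\subseteq\operatorname{pt}(q)$, the value of $\varphi(t_K,a(m))$ under $L^q_\xi$ equals that of $\varphi(t_K,q\restriction\xi)$ under $S$.

We also regard a sound token $q$ as the *constant state* with set $C_q$ and with all anchors and outputs equal to $q$.

**Lemma 5.** *Each $q_\beta(b)$ is sound for all $\mathfrak A\in M$. For almost every index, $m_{q_\beta(b)}$ is sound for all $\mathfrak A\in M$ simultaneously.*

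*Proof.* Induct on $\beta$. The second assertion follows from the first by (W2) and (2).

Let $c=q_\xi(b)$ with $\xi<\beta$. The law $V_c$ has time marginal $S$ and absorbs a further draw from $S$. It truncates correctly by (W1), concentrates on sound states with $C=M_0$, and is tame over a countable set. It satisfies (iv) by the tameness of $S$ and (W1). Reflecting these properties as in Lemma 3 gives (i), (iii) and (iv) for $L_c$.

The law $L_c$ followed by $\operatorname{out}$ is $(QR)_c$. The two laws in (ii) are therefore $QR\cdot L_{q_\eta(b)}$ and $e\cdot L_{q_\eta(b)}$. Both equal $L_{q_\eta(b)}$ by Lemma 4. ∎

Hereditarily deleting payload entries other than the first two is called *projecting*. Projection commutes with shifts and launches and preserves soundness. By (W1) and (R1), it takes $q_\beta(b)$ to the token built over the smaller payload.

A *row* is a finite sequence $u_1,\dots,u_N$ of sound states, called *items*, with $u_i\in C_{u_j}$ for $i<j$. The points of a row increase. An item of level $0$ may be *frozen*, and then time no longer acts on it. There are three operations.

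- **Wait.** Draw $t\sim S$ and shift the items by $t$.
- **Move $u$ to a lower level $\xi$.** Wait, draw $q\sim\operatorname{out}(u)$, and draw $(t,m)\sim L^q_\xi$. Replace $u$ by $m$ and shift the other items by $t$.
- **Freeze $u$.** Move it to level $0$ and declare it frozen.

By soundness the result is a.s. a row. If a predicate depends only on truncations to level $\delta$, its value after a move to level $\xi\ge\delta$ does not depend on $\xi$. We therefore usually omit levels.

**Lemma 6.**

(A) *A launch followed by a wait, or by a move of the new state, has the same law as the launch alone. Hence consecutive moves of one item count as one move. On the other items, a move acts as a wait.*

(B) *Let $\varphi$ be a formula over $C_v$ about the items before $v$ and a truncation of $a(v)$. Its almost sure value after any operation is the same as if $a(v)$ had been held fixed.*

*Proof.* Part (A) is (i) and (ii).

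For (B), a wait is tame, and a move of an item after $v$ acts as a wait. A move of an item before $v$ is a composite of tame laws, since its outputs $q$ belong to $C_v$ and so $B_q\subseteq C_v$. If $v$ itself moves, (iv) replaces the new anchor by the drawn output and the launch by a wait. That output can be replaced by the current anchor, and the initial wait is tame. ∎

We *maintain* conditions as follows. If a condition holds a.s. after a planned sequence of moves, we choose the outcome of the first move so that it holds a.s. after the rest.

By (A), we may also insert waits, or repeat the current move finitely often, deciding as we go. After each repetition we require both that the rest of the plan succeeds and that one more repetition followed by the rest succeeds.

## 6. Words and games

Consider words over $\{1,2\}$, with consecutive equal letters collapsed. If $\pi$ contains both letters, $H_\pi(u,v,w)$ means the following: after moving $u$ and $v$ in the order $\pi$, with the last move of each a freeze, $\{\operatorname{pt}u,\operatorname{pt}v,w\}\in H$ a.s. For an arbitrary word $\pi$, put
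$$H^*_\pi=H_{\pi12}\vee H_{\pi21}.$$
By (A), $H_{i\pi}$ holds exactly when $H_\pi$ holds a.s. after a move of item $i$. The same is true of $H^*$.

**Lemma 7.** *No row of $n$ states satisfies $H_\pi(u_i,u_j,\operatorname{pt}u_l)$ for all $i<j<l$. No row of $n^*$ states satisfies $H^*_\emptyset(u_i,u_j,\operatorname{pt}u_l)$ for all $i<j<l$.*

*Proof.* If $\pi=(12)^k$, move all items in $k$ increasing rounds. If $\pi=(12)^k1$, add a decreasing round. Words beginning with $2$ are symmetric. Freeze in the last round. Each pair sees $\pi$, so by (A) and (B) the resulting points a.s. form a clique. The second assertion follows by Ramsey's theorem. ∎

Fix an integer $h\ge4n^*+4$; it will be specified further in §9. Define $U_\rho(u,v,w)$ recursively to mean that, almost surely after a wait, one of the following holds:

- $H_\pi(u,v,w)$ for some $\pi$ of length at least $h$ beginning with $2$;
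- for some $\rho'<\rho$ and one of the two items, $U_{\rho'}$ holds a.s. after a move of that item.

Write $U=U_{\rho^*}$. These predicates depend on truncations below $\gamma$.

The pair $(u,v)$ is *ready* for $w$ if $U$ holds a.s. after a move of $v$. It is *$\rho$-safe* for $w$ if $U_\rho$ fails and $H_\pi$ fails for all $|\pi|\le h$. If an item is frozen, safety means instead that freezing the other, if necessary, a.s. gives a non-edge with $w$.

All these properties persist a.s. under waits. Readiness also persists under moves of $v$.

**Lemma 8.**

(a) *If $\rho'<\rho$, a $\rho$-safe pair is a.s. $\rho'$-safe after a move or freeze of either item.*

(b) *If $U$ holds a.s. after a launch of the first item, then so does readiness.*

(c) *Let $|\pi|\le h-4$. From a ready pair one can reach $H^*_\pi(u,v,w)$ by finitely many waits and moves of $u,v$, including at least one move of $u$. Further almost sure conditions may be imposed at each step.*

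*Proof.* (a) The failure of $U_{\rho'}$ is part of the definition. If a word $\pi$ of length at most $h$ holds a.s. after move $i$, then $H_{i\pi}$ holds now. This is excluded directly if $|i\pi|\le h$, and otherwise it implies $U_1$. For freezes use the words $12$ and $21$. If an item is already frozen, use (A).

(b) Consider pairs that are a.s. not ready after a move of the first item. We show by induction on $\rho\le\rho^*$ that $U_\rho$ a.s. fails after that move.

Almost every resulting pair, also after a further wait, is not ready and is again a pair of this kind. The induction hypothesis excludes a move of the first item as a witness to $U_\rho$. Each of the other possible witnesses implies readiness. This completes the induction. By (A), the assertion for moves gives the one for launches.

(c) Move $v$ to obtain $U$, and follow its definition. The ranks decrease, so we reach $H_\tau$ with $|\tau|\ge h$. One of the collapsed words $\pi12,\pi21$ is a suffix of $\tau$ omitting at least two letters. Play the omitted letters. ∎

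We call the procedure in (c) a *game*. It consumes at most $\omega+\rho^*+1$ levels, so any fixed finite number of games fits between $\gamma'$ and $\theta$.

A *schedule* on $1,\dots,N$ specifies sets $A_v\subseteq\{1,\dots,v-1\}$. *Phase $v$* consists of two rounds, in each of which the members of $A_v$ move in increasing order, followed by a move of $v$. In the second round we may replace the move of $u$ by a game between $u$ and $v$. For the items before $v$, this still counts as one move of $u$.

**Lemma 9.** *If $q$ is a sound token of level at least $\theta$, then for almost every $u$ launched from $q$, the pair $(u,q)$ is $\rho^*$-safe for $\operatorname{pt}q$.*

*Proof.* Put $w=\operatorname{pt}q$. Suppose that $H_\pi(u,q,w)$ holds a.s. for some $\pi$. Run the rounds of Lemma 7 for the word $1\pi$ on $n$ copies of $q$. The first round is increasing, and (B) applies to each copy once its predecessors have been launched. We obtain a clique, a contradiction.

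Suppose instead that $U(u,q,w)$ holds a.s. Build a row of $n^*$ items with the schedule $A_v=\{1,\dots,v-1\}$, appending a copy of $q$ at the start of each phase. For each item $u$, maintain that $U(u,q,w)$ holds a.s. after a move of $u$.

By Lemma 8(b), the first round of phase $v$ makes each pair $(u,v)$ ready. In the second round, play a game to reach $H^*_\pi(u,v,w)$, where $\pi$ is the word induced on this pair by the rest of the schedule. Its length is at most $4n^*$. Maintain these conditions.

Each later item starts with point $w$, so by (B) we can also maintain the conditions for its point. The final row contradicts Lemma 7. ∎

## 7. Branching

In this section formulas belong to the base structure. A *rule* for a sound state $m$ is an ultrafilter $\kappa$ on pairs $(y,g)$, where $y\in C_m$ is a sound token of the same level as $m$ and $g\in\Sigma$. We require:

(K1) The second marginal is $G$. The first marginal, followed by a launch, gives the same law as $\operatorname{out}(m)$ followed by that launch.

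(K2) For each $\xi$, finite $K\subseteq C_m\cap\omega_1$ and $\varphi$ over $C_m$, almost every $(y,g)$ has the following property. With $a=a(m[g])$, the formula $\varphi(t_K,u,a)$ has the same value for $(t,u)\sim L^y_\xi$ as for $(t,u)\sim L^a_\xi$.

We now allow states to be *decorated* with a rule for each shift $m[s]$. Decorations are shifted and truncated along with the state. Soundness is defined as before, with this extra requirement at every level.

To **branch** an item $v$, first wait. Draw $(y,g)$ from the current rule of $v$, and replace $v$ by $v[g]$. Draw $(t,v^-)$ from a launch of $y$, shift the old items by $t$, and insert the *child* $v^-$ immediately before $v$. The result is a.s. a row, and the following hold.

1. On the child together with the items other than $v$, branching acts as a move of $v$. This is (K1).
2. On any two old items it acts as a wait, by Lemma 1(b).
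3. Lemma 6(B) remains valid for every old item other than $v$, by tameness.
4. A formula over $C_v$ about $a(v)$ and the items before $v$, including the child, has the same value as if we held $a(v)$ fixed, waited, and launched the child from $a(v)$.

For (4), use in turn the tameness of the launch of $y$, (K2), the continuity of anchors, and the tameness of the first wait.

For a state $m$ and $w<\omega_1$, let
$$Y_w=\{(y,g):U(u,m[g]t,w)\text{ for almost every }(t,u)\text{ launched from }y\}.$$
Say that $w$ *defeats* $\kappa$ if $Y_w\in\kappa$.

**Proposition 10.** *Let $q$ be a sound decorated token of level $\theta+1$. For almost every state launched from $q$, the ordinal $\operatorname{pt}q$ defeats its rule.*

*Proof.* Launch $v$ from $q$, and then branch $v$.

*No fixed $H_\pi(v^-,v,\operatorname{pt}q)$ holds almost surely.* Suppose one does. By (A), we may assume that $\pi$ begins with $1$. Let $\Lambda_\pi(v,w)$ say that branching $v$ a.s. gives $H_\pi(v^-,v,w)$. Start with a row $(v,q)$ and branch the leftmost item $n-2$ times, maintaining:

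- $H_\pi$ holds on all triples of items;
- for the leftmost item $v$ and each later item $w$, $\Lambda_\pi(v,\operatorname{pt}w)$ holds, and holds a.s. after a move of $v$;
- almost every $u$ launched from the anchor of the leftmost item $v$ satisfies $\Lambda_\pi(u,\operatorname{pt}v)$.

The second condition supplies the new triples containing both child and parent. The other new triples follow from (1) and $1\pi=\pi$. The third condition and (4) give the second condition for the child and its parent. Everything else persists by (1)–(4) and Lemma 6. The resulting row contradicts Lemma 7.

*Construction of an independent set.* Suppose the proposition fails. Let $\Lambda(v,w)$ say that branching $v$ a.s. makes $(v^-,v)$ $\rho^*$-safe for $w$. A launch absorbs a subsequent wait, so by the first part $\Lambda(v,\operatorname{pt}q)$ holds for almost every launched $v$.

We build a sequence of rows whose items have ranks at most $\alpha$. Items of rank $0$ are frozen, and an item of rank $\beta>0$ has level $\gamma+\beta$. Safety of a pair is taken at the natural sum of its ranks. We maintain the following, where $u<v<w$ denote items in row order.

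(I1) $(u,v)$ is safe for $\operatorname{pt}w$.

(I2) If $v$ is not frozen, $(u,a(v))$ is safe for $\operatorname{pt}v$, with $a(v)$ given the rank of $v$.

(I3) If $v$ is not frozen, $\Lambda(v,\operatorname{pt}w)$ holds, and holds a.s. after a move of $v$.

(I4) If $v$ is not frozen, almost every $u'$ launched from $a(v)$ satisfies $\Lambda(u',\operatorname{pt}v)$, and $(u',a(v))$ is $\rho^*$-safe for $\operatorname{pt}v$.

Start with one item of rank $\alpha$, launched from $q$. Lemma 9 and (iv) give (I4).

Branch any unfrozen item $v$, giving the child any smaller rank. The conditions hold a.s. afterwards, for these reasons:

- Instances not involving the child persist by (2)–(4).
- Instances involving the child but not $v$ follow from (1), Lemma 6 and Lemma 8(a).
- (I1) for $(v^-,v,w)$ follows from (I3) and (3).
- (I1) for $(u,v^-,v)$ follows from (I2), (4) and Lemma 8(a).
- (I2) and (I3) for $(v^-,v)$ follow from (I4), (4) and (A).

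This covers a frozen child too, because a launch to level $0$ equals a higher launch followed by a freeze.

Now branch $\omega$ times, arranging that every item of rank $\beta>0$ receives children of ranks $\beta_i<\beta$ with $\sum_{i<\omega}\omega^{\beta_i}=\omega^\beta$. The frozen points have order type $\omega^\alpha$. By (I1) they are independent, a contradiction. ∎

## 8. A finite lemma

We shall need to play games for arbitrarily many ordinals $w$ while keeping $h$ fixed. The following schedule makes this possible.

Let $N\ge2$ and $\nu\ge1$ be integers. For $1\le l\le N$ put
$$I=\{(i,j):0\le i<j\le N\},\qquad I_l=\{(i,j)\in I:i\ne l,\ j\ge l\},\qquad\Omega_l=\nu^{I_l}.$$
Vertices in different classes $\Omega_l$ are adjacent if they agree on their common coordinates. Each $x\in\nu^I$ gives a clique with vertices $x_l=x\restriction I_l$.

Order the vertices by class and then lexicographically, with $I$ itself ordered lexicographically. Use the schedule in which $A_v$ is the set of earlier neighbours of $v$.

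**Lemma 11.**

(a) *If $u<v$ are adjacent, the schedule from the last move of phase $v$ onwards induces on $(u,v)$ a word of length at most $7N$.*

(b) *Let $F,\mathcal C$ be finite nonempty sets, and let $\nu$ be sufficiently large. Suppose that each labelling $\lambda$ of the edges by $F$ determines a colouring of the edges by $\mathcal C$. Suppose also that the colour of $uv$, for $u<v$, depends only on labels of edges with both ends before $v$.*

*Then there is a pattern $(c_{ij})_{i<j}$ with this property: for every $w\in F$ there are $\lambda$ and $x$ such that each edge $x_ix_j$ has label $w$ and colour $c_{ij}$.*

*Proof.* (a) Let $u\in\Omega_i$ and $v\in\Omega_j$. In the remaining phases of $\Omega_j$, the item $v$ does not move.

In a later class, the neighbours of $u$ differ only in coordinates with first entry $i$. The neighbours of $v$ agree in all coordinates with first entry less than $j$. They therefore lie in an interval containing at most one neighbour of $u$. So this class contributes a subword of $1\,2\,(1212)\,2\,1$, whose collapsed length is $7$.

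(b) Here we use ordinary probability. Choose $\lambda$ and $x$ uniformly and independently, and fix a pattern occurring with probability at least $|\mathcal C|^{-N^2}$. Let $\zeta_{ij}$ indicate that $x_ix_j$ has colour $c_{ij}$, and let $\eta_{ij}$ indicate that it has label $w$.

In $\mathbb E\prod\zeta_{ij}\eta_{ij}$, replace the factors $\eta_{ij}$ by $1/|F|$ one at a time, in order of decreasing $j$. It suffices to show that each change tends to $0$ uniformly as $\nu\to\infty$. The change at $ij$ is at most
$$\delta=\Bigl|\mathbb E\,f\prod_{i'<j',\ j'>j}\zeta_{i'j'}\Bigr|,$$
where $f$ is $\eta_{ij}-1/|F|$ times other indicators whose upper class is at most $j$.

Put $\Gamma=I_i\cup I_j$. For fixed $\lambda$, each displayed factor $\zeta_{i'j'}$ is independent of some coordinate in $\Gamma$: of $(i',j)$ if $i'<j$, and of $(0,i)$ otherwise. Applying Cauchy–Schwarz once for each coordinate of $\Gamma$ gives
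$$\delta^{2^{|\Gamma|}}\le\mathbb E\prod_{\epsilon\in2^\Gamma}f(x^\epsilon),$$
where each coordinate in $\Gamma$ has two independent values and $\epsilon$ selects between them.

With probability at least $1-|\Gamma|/\nu$, the two values differ in every such coordinate. The edges $x_i^\epsilon x_j^\epsilon$ are then distinct. Choose one whose upper end is latest. Its label affects only its own factor $\eta_{ij}-1/|F|$, which has mean zero. Hence the right side is at most $|\Gamma|/\nu$. ∎

## 9. Building a clique

For a state $u$ of level above $\gamma$, let $d(u)$ be the distribution obtained by moving $u$ to level $\gamma$, drawing from $\operatorname{out}$, and forgetting time. By (A), membership of a given set in $d(u)$ persists under moves and waits. By (ii),
$$d(u)\text{ followed by a launch}\;=\;\operatorname{out}(u)\text{ followed by that launch}.\tag{3}$$
For $q=q_\theta(b)$ we have $d(q)=e_{q_\gamma(b)}$.

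A pair $(u,v)$ *passes* a relation $D$ if $D(y,a(v)\restriction\gamma)$ holds for almost every $y\sim d(u)$. In a row sound for a structure containing $D$, passing persists by Lemma 6. A *test* for $b$ is a relation $D\in M$ passed by $(q_\theta(b),q_\theta(b))$. Tests pull back to larger payloads along projections.

An *$\ell$-diagram* consists of a partition of some $\{1,\dots,N\}$ into $\ell$ nonempty consecutive intervals, called layers, and words $\pi_{ij}$ for $i<j$. A row *realises* it if $H^*_{\pi_{ij}}(u_i,u_j,\operatorname{pt}u_l)$ holds whenever $i<j<l$ lie in three different layers.

We prove the following for every $\ell\ge2$.

> $(*)_\ell$. Let $b$ be a payload and $D$ a test for it. Let $E\in M$ contain almost every state launched from $q_\theta(b)$ to level $\gamma'$. Then every $\ell$-diagram is realised by a row of members of $E$ all of whose pairs pass $D$.

This will finish the proof for $\omega_1$. Indeed, $(*)_{n^*}$, with singleton layers and empty words, contradicts Lemma 7.

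For $\ell=2$ there are no conditions on triples. Put $q=q_\theta(b)$, and choose the items successively from its launch, discarding time. Require each item $u$ to lie in $E$, to contain the earlier items in $C_u$, and to be such that $(u,q)$ passes $D$. By (iv), we can also require the earlier items to pass $D$ with $u$.

**Assume $(*)_\ell$ for the rest of this section.**

### Choosing the items one at a time

Fix $b$, a test $D$, an $\ell$-diagram on $N$ vertices with a schedule, and a $\sigma$-ideal $J$. Define predicates by downward recursion, using levels below $\gamma'$:

- $\Psi_N(\bar u)$ says that $\bar u$ realises the diagram.
- $\Theta_v(u_1,\dots,u_{v-1},a)$ says that each $(u_i,a)$ passes $D$, and that appending the constant state $a$ and executing phase $v$ gives $\Psi_v$ a.s.
- $\Psi_{v-1}(\bar u)$ says that the set of tokens $a$ of level $\gamma'$ satisfying $\Theta_v(\bar u,a)$ is $J$-positive.

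In a row sound for a structure containing these predicates, replacing the item $v$ by its anchor does not change whether phase $v$ gives $\Psi_v$. Indeed, in the last move the output can be replaced by the current anchor, and then Lemma 6(B) applies.

**Lemma 12.** *If $J\in\mathcal I(q_{\gamma'}(b))$, then $\Psi_0$ holds.*

*Proof.* Let $\mathfrak A\in M$ contain $D$ and these predicates. The token $q_{\gamma'}(b)$ avoids every $J$-null set definable in $\mathfrak A$ over its own set $C$. Let $E$ consist of the $\mathfrak A$-sound states all of whose anchors have this property. By (W1) and (R2), almost every launched state is in $E$.

Prefix each word of the diagram with the word that the whole schedule induces on that pair. Apply $(*)_\ell$ to this new diagram. Executing the schedule on the resulting row gives $\Psi_N$ a.s.

Suppose that $\Psi_v$ holds a.s. after phase $v$. Then a.s. before that phase, $\Theta_v(\bar u,a)$ holds for the current anchor $a$ of item $v$. That item has not yet moved, and $\bar u\in C_a$. So the set defined by $\Theta_v(\bar u,\cdot)$ is positive, which is $\Psi_{v-1}$. Descend to $\Psi_0$. ∎

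### Manufacturing rules

Fix an instance of $(*)_{\ell+1}$, with payload $b^*$, test $D^*$ and set $E^*$. Let $\Delta$ consist of the first $\ell$ layers of its diagram, and let $N$ now be the number of vertices of $\Delta$. Choose
$$h\ge4n^*+7N+\max|\pi_{ij}|+4.$$

A *request* consists of a payload $b$ extending $b^*$ and a family $D=(D_x)_{x\in\mathbb V}\in M$ such that $D_x$ is a test for $b$ whenever $x\in M_0$.

Fix a request. For almost every index, the state $m=m_{q_\theta(b)}$ is *rich*. This means that it is sound for all $\mathfrak A\in M$ and has the following property.

> Let $s\in\Sigma$ and $A\in G$. Take any $\ell$-diagram with a schedule, and any finite conjunction of $D^*$ and tests $D_x$ with $x\in M_0$. Then there is an ideal $J'\in M$ for which $\Psi_0$ holds, and every $J'$-positive set in $M$ contains $a(m[sg])\restriction\gamma'$ for some $g\in A$.

To prove this, let $\mathcal P\in M$ be the class of ideals for which $\Psi_0$ holds for all diagrams, schedules and finite conjunctions, allowing all $x\in\mathbb V$. By Lemma 12 and elementarity, $\mathcal I(q_{\gamma'}(b))\subseteq\mathcal P$. Apply (W3).

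If $A$ is dense above $g_0$, let $J'$ be the projection of $J|X_{sg_0}$. A $J'$-positive set in $M$ pulls back, inside $X_{sg_0}$, to some $X_{sg_0{}^\frown j}$. Any $g\in A$ extending $g_0{}^\frown j$ is as required.

Shifts of rich states are rich.

**Lemma 13.** *For a rich state $m$ there are ultrafilters $\kappa_{ij}$ on $M_0\times\Sigma$, for $1\le i<j\le N$, with these properties.*

(a) *The marginals of each $\kappa_{ij}$ are $d(m)$ and $G$.*

(b) *For each $x\in M_0$, we have $D_x(y,a(m[g])\restriction\gamma)$ for almost every $(y,g)\sim\kappa_{ij}$.*

(c) *Suppose that $w$ defeats every $\kappa_{ij}$, and that a move of $m$ to level $\gamma'$ lands a.s. in a set $E$. Then some row in $E$ realises $\Delta$, has all pairs passing $D^*$, and satisfies $H^*_{\pi_{ij}}(u_i,u_j,w)$ for all $i<j$.*

*Proof.* Fix a finite nonempty $F\subseteq\omega_1$, a set $E$ as in (c), sets $Z\in d(m)$ and $A\in G$, and a finite conjunction $D'$ of $D^*$ and tests $D_x$. Put
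$$O=\{(y,g)\in(Z\cap M_0)\times A:D'(y,a(m[g])\restriction\gamma)\}.$$
It suffices to find points $p_{ij}\in O$ such that the conclusion of (c) holds for every $w\in F$ for which all $p_{ij}$ lie in $Y_w$. The limits of these points, along an ultrafilter cofinal in the directed set of such data, then satisfy (a)–(c).

Let $\mathcal C$ be the partition generated by the sets $Y_w$ for $w\in F$. Take the graph and schedule of Lemma 11. Form an $\ell$-diagram on its vertices by giving $\Omega_i$ the layer of $i$, and pairs in $\Omega_i\times\Omega_j$ the word $\pi_{ij}$. Words inside a class are irrelevant.

Let $A'$ be the set of $g$ such that $g^{-1}A\in G$, $Z\in d(m[g])$, and a move of $m[g]$ lands a.s. in $E$. Since $G$ is idempotent, $A'\in G$. Apply richness to $A'$, this diagram and schedule, and $D'$.

For each labelling $\lambda$ we build a row, always choosing the least permissible outcome. We keep all levels above $\gamma'$. We maintain soundness for a structure containing the relevant predicates, passing of $D'$, and the conditions $Z\in d(u)$. We also maintain that each item ends with its truncation in $E$.

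At the start of phase $v$, the predicate $\Psi_{v-1}$ holds and all items lie in $M_0$. Proceed as follows.

1. By richness, append an item $m[g]$ with $g\in A'$ whose anchor satisfies $\Theta_v$.

2. Execute the first round. After the wait that begins the move of $u\in A_v$, arrange that the new item is $m[g']$ with $g'\in A$. The ultrafilter $d(u)\times\{g'\}$ then contains $O$. Colour the edge $uv$ by the cell of $\mathcal C$ that belongs to this ultrafilter.

   Complete the move of $u$ so that $(u,v)$ is ready for every $w\in F$ whose set $Y_w$ contains that cell. This is possible by equation (3) and Lemma 8(b).

3. Execute the second round. If the colour of $uv$ is contained in $Y_{\lambda(uv)}$, play a game to reach $H^*_{\tau\pi_{ij}}(u,v,\lambda(uv))$. Here $u\in\Omega_i$, $v\in\Omega_j$, and $\tau$ is the word induced by the rest of the schedule. Lemma 11(a) shows that $h$ is large enough. Maintain this condition from then on. If the colour is not contained in $Y_{\lambda(uv)}$, just move $u$.

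4. Move $v$ so that $\Psi_v$ holds.

The last step is possible because the games do not disturb the plan supplied by $\Theta_v$. Repeated moves of an old item collapse by Lemma 6(A), and the extra moves of $v$ are harmless by Lemma 6(B).

The final row realises the large diagram. The colours in phase $v$ were determined before any label of that phase was used. Lemma 11(b) therefore gives a pattern $(c_{ij})$. Each of its cells meets $O$, so choose $p_{ij}\in c_{ij}\cap O$.

Suppose that $w\in F$ and all $p_{ij}\in Y_w$. Take a labelling and a clique $x_1,\dots,x_N$ with this pattern and with all labels equal to $w$. The game for $w$ was played on every edge of this clique. Its items, truncated to level $\gamma'$, form the required row. ∎

### Completing the induction

We need rules that pass tests defined from those same rules. A limit over requests provides them.

Order requests by inclusion of their payload entries and tests. This order is directed. Let $\mathcal F$ be an ultrafilter containing all its cones. For $c\in\mathbb V$, define $\widehat{\mathcal W}_c$ as follows:

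- draw a request $(b,D)\sim\mathcal F$, so that $c$ is an entry of $b$;
- draw an index from $\mathcal W$, so that $m=m_{q_\theta(b)}$ is rich;
- decorate $m_c$, at each shift $s$, with the ultrafilters of Lemma 13 for $m[s]$, replacing each token $y$ by the entry of its payload corresponding to $c$.

Choose the ultrafilters of Lemma 13 as functions of the state and $D$. There are only countably many such inputs, so $\widehat{\mathcal W}_c$ has countable support.

Any given property in $M$ of $q_\theta(b)$ holds, for almost every index, for all anchors and outputs of $m$. Since $d(q_\theta(b))=e_{q_\gamma(b)}$, any given property in $M$ of $q_\gamma(b)$ likewise holds $d(m[s])$-almost everywhere, for all $s$. In particular, $\widehat{\mathcal W}$ commutes with functions in $M$, such as truncation.

Construct tokens $\widehat q_\beta$ over $b^*$ as in §5, using $\widehat{\mathcal W}$ in place of $\mathcal W$. Forgetting decorations takes $\widehat q_\beta$ to $q_\beta(b^*)$. The proof of Lemma 5 applies unchanged, once we check that the decorations for $c=\widehat q_\beta$ are a.s. rules.

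Every launch $L$ of $c$ satisfies $e\cdot L=L$, because $eQ=Q$. Thus, for the token $q_\theta(b)$, descending by $d$ and then launching the payload entry $c$ gives the same law as launching that entry directly. This identity transfers to all outputs of $m$. Together with Lemma 13(a), it gives (K1).

The same identity says that the instances of (K2), read in that payload entry, form a family of tests. Almost every request includes this family, so Lemma 13(b) gives (K2).

Hence $\widehat q_{\theta+1}$ is a sound decorated token for each of the finitely many choices of $ij$.

Lemma 13(c) also holds for almost every state drawn from $\widehat{\mathcal W}_{\widehat q_\theta}$ and for all its shifts, with rows and $E$ taken over the payload $b^*$. To see this, note that a token over $b$ has two projections to a token over $b^*$. One deletes the extra payload entries. The other takes the entry corresponding to $\widehat q_\theta$, forgets decorations and truncates. They agree at $q_\theta(b)$ and $q_\gamma(b)$, hence on all anchors and outputs of $m$ and almost everywhere for the rules. All notions in (c) respect these projections.

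Property (c) belongs to $M$, so by (R2) it holds for almost every state $u$ launched from $\widehat q_{\theta+1}$. By Proposition 10, the ordinal $z$ a.s. defeats all the rules of $u$.

Put $q=q_\theta(b^*)$ and
$$E=\{u'\in E^*\cap M_0:(u',q)\text{ passes }D^*\}.$$
For almost every such $u$, the projection of its move lands a.s. in $E$, by Lemma 6(A). We obtain a row $u_1,\dots,u_N$ in $E$ that realises $\Delta$, has all pairs passing $D^*$, and satisfies
$$H^*_{\pi_{ij}}(u_i,u_j,z)\qquad(i<j\le N).$$

Append the last layer by successive launches from $q$, discarding time, as in the case $\ell=2$. By (iv), each new anchor can be required to agree with $q$ on finitely many formulas about the earlier items. So all pairs pass $D^*$, and the displayed relations hold with each new point in place of $z$.

This proves $(*)_{\ell+1}$, and with it $\omega_1\to(\alpha,n)^3$. ∎

## 10. Sets of reals

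Let $X\subseteq\mathbb R$ be uncountable. Choose an injection $r:\omega_1\to X$, add it to the base structure, and pull the hypergraph back to $\omega_1$. We need an independent set of type $\omega^\alpha$ on which $r$ increases.

For each index $(\bar c,J,Y)$ with $z$ an entry of $\bar c$, some member of $Y\cap M$ has a corresponding entry $z'$ with $r(z')<r(z)$. Indeed, the set of possible values $r(z')$ belongs to $M$, contains $r(z)\notin M$, and has a coinitial subset contained in $M$. The $\mathcal W$-limit of these choices is an instant reflection $P$. Use Lemma 4 to arrange that $Q=PP'$.

For every rational $s>r(z)$, a state drawn from $P'\cdot V_{q_0(b)}$ a.s. has a point $x$ with $r(x)<s$. Reflect this statement by $P$. Since $r(z')<r(z)$ almost surely, a frozen launch from $q_\theta(b)$ a.s. has a point $x$ with $r(x)<r(z)$. The same holds for the decorated tokens.

Add two conditions to the construction in Proposition 10:

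- for items $u<v$, freezing $u$ if necessary a.s. gives a point $x$ with $r(x)<r(\operatorname{pt}v)$;
- a frozen launch from the anchor of an unfrozen item $v$ a.s. gives a point $x$ with $r(x)<r(\operatorname{pt}v)$.

They are maintained exactly as (I3) and (I4) are, and they make $r$ increasing on the final independent set. That construction was the only use of the assumption that no independent set exists. Therefore $X\to(\alpha,n)^3$. ∎
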